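# On adiabatic K-stability of Fano fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a flat klt Fano fibration is uniformly adiabatically K-stable if and only if it is slope stable and its base is uniformly K-stable in a log-twisted sense. The dimension of the base and the singular fibers are unrestricted, and the general fiber may have continuous automorphisms. As an application, we obtain cscK metrics on conic bundles.

## 1. Introduction

Let $f:(X,H)\to(B,L)$ be a polarized fibration. A basic problem is to decide whether the adiabatic classes $H+jL$, $j\gg0$, are K-stable or contain constant scalar curvature Kähler (cscK) metrics.

For smooth fibrations, such metrics were constructed by Hong [Ho] on projectivized stable bundles, and by Fine [Fi] when the fibers have no holomorphic vector fields. Dervan–Sektnan [DS1] and Ortu [Or] treated more general fibers, assuming that an optimal symplectic connection exists. Building on Ross–Thomas [RT], Dervan and Sektnan [DS2] also introduced fibration stability. Their work suggests the following statement (see [Ha1, §1]).

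**Conjecture.** *A smooth stable fibration whose base has a twisted cscK metric is adiabatically K-semistable.*

A condition on the base is necessary by Dervan–Ross [DR].

Less is known when there are singular fibers. Hattori [Ha1] introduced $\mathfrak f$-stability and showed that it restricts the singularities of $X$, especially for Fano fibrations. In [Ha2] he characterized uniform adiabatic K-stability of Calabi–Yau fibrations over curves. There are also existence results for parabolic ruled surfaces [RS] and Lefschetz pencils [SD].

In this paper, we give a necessary and sufficient condition for Fano fibrations over a base of any dimension. Let $(X,\Delta)$ be a projective klt pair with log discrepancy $A$, and let $f:X\to B$ be a flat fibration such that $H=-(K_X+\Delta)$ is $f$-ample. We call $f$ a *flat Fano fibration*. Two conditions appear.

* **Slope stability.** A valuation $v$ trivial on $\mathbb C(B)$ defines subsheaves $F^t_v\mathcal E_k=\{v\ge t\}$ of $\mathcal E_k=f_*\mathcal O(kH)$, which has rank $r_k$. Call a nontrivial such $v$ *special* if $A(v)$ equals its expected vanishing order on the generic fiber. We say that $f$ is *slope stable* if the generic fiber is K-semistable and every special $v$ satisfies
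$$W(v):=\lim_{k}\frac1{k^2r_k}\int_0^\infty\Big(\frac{\deg\mathcal E_k}{r_k}\operatorname{rk}F_v^t\mathcal E_k-\deg F_v^t\mathcal E_k\Big)dt>0.\tag{1.1}$$
* **Stability of the base.** The fibration induces a log discrepancy $A_f$ and a canonical class $K_f$ on $B$, which record the singular fibers and the CM line bundle. We require uniform K-stability of $(B,L)$ with respect to these data (Definition 2.5).

**Theorem A** (Theorem 5.1). *A flat Fano fibration is uniformly adiabatically K-stable if and only if it is slope stable and its base is uniformly K-stable.*

We test K-stability on all divisorial measures. Hence [BJ3, Theorem D] and Li's existence theorem [Li] give the following.

**Corollary B.** *If these conditions hold, $X$ is smooth and $\Delta=0$, then $c_1(-K_X+jL)$ contains a cscK metric for all $j\gg0$.*

Thus a uniform version of the conjecture, and its converse, hold for Fano fibrations with singular fibers. For conic bundles both conditions are explicit.

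**Theorem C** (Theorem 6.2). *Let $f:X\to B$ be a flat conic bundle between smooth projective varieties, with discriminant $\Gamma$, and let $n=\dim B$. Then $f$ is uniformly adiabatically K-stable if and only if*

1. *$(B,\frac14\Gamma;L)$ is uniformly K-stable, and*
2. *$2(\Sigma^2\cdot L^{n-1})+(\Gamma\cdot L^{n-1})>0$ for the closure $\Sigma$ of every rational section.*

*In particular, every standard conic bundle over $\mathbb P^2$ with $\deg\Gamma\ge4$ has cscK metrics.*

Slope stability is the valuative counterpart of the positivity of the invariants $W_0$ and $W_1$ of [DS2], [Ha1]. We do not prove that it is equivalent to their definition by degenerations. We also do not treat non-flat fibrations or polystable total spaces.

We briefly explain the proof. The Mabuchi functional is the sum of a term controlled by the base and an intersection number $q$. Along special valuations it is only of order $1/j$, so we must estimate $q$ up to $o(1/j)$. Over a curve, $q$ is an asymptotic Bogomolov discriminant. We reduce to this case by slicing along hyperplanes, and show that the slices have almost the same generic fiber. A limit argument then produces a special valuation with $W\le0$.

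The slicing is that of Abban–Zhuang [AZ], and the limit argument adapts Blum–Jonsson [BlJ]. The function $A_f$ is related to the relative stability threshold of [BLXZ].

### Outline of this paper

In §2 we fix notation, and in §3 we recall the estimates we need. In §4 we prove an asymptotic Bogomolov inequality for arbitrary flat fibrations. We prove Theorem A in §5 and Theorem C in §6.

## 2. Notation

We work over $\mathbb C$, write line bundles additively and omit pullbacks. The integer $k$ is always sufficiently divisible. Let $Y$ be a normal projective variety of dimension $p$, let $P$ be an ample $\mathbb Q$-line bundle, and put $V=(P^p)$.

**Definition 2.1** (Metrics, [BJ1]). A *divisorial valuation* is $c\operatorname{ord}_E$ with $c\in\mathbb Q_{\ge0}$. A *divisorial measure* is a probability measure supported on finitely many of them. For a section $s$, put $\log|s|(v)=-v(s)$.

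An *FS metric* on $P$ is a function
$$\varphi=k^{-1}\max_a(\log|s_a|+\chi_a),$$
where the $s_a$ generate $kP$ and $\chi_a\in\mathbb Q$. These correspond to ample test configurations, and $\sup\varphi$ is the value at the trivial valuation. A *metric* is a difference of FS metrics. The zero metric on a line bundle is denoted by the line bundle itself.

We write $(\varphi_0\cdots\varphi_p)$ for the intersection number of the compactified test configurations. On FS metrics it is increasing in each variable.

**Definition 2.2** (Functionals, [BJ3]). Let $\operatorname{MA}(\varphi)$ be the Monge–Ampère probability measure and $\operatorname{tr}_P\Theta=p(\Theta\cdot P^{p-1})/V$. Put
$$E(\varphi)=\frac{(\varphi^{p+1})}{(p+1)V},\qquad J(\varphi)=\sup\varphi-E(\varphi),\qquad I(\varphi,\psi)=\int(\varphi-\psi)(\operatorname{MA}\psi-\operatorname{MA}\varphi),$$
$$\|\mu\|_P=\sup_\varphi\Big(E(\varphi)-\int\varphi\,d\mu\Big),\qquad J_\mu(\varphi)=\|\mu\|_P-E(\varphi)+\int\varphi\,d\mu .$$
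Also put $\nabla_\Theta E(\varphi)=(\Theta\cdot\varphi^p)/V-\operatorname{tr}_P\Theta\cdot E(\varphi)$. For a metric $\theta$ on $\Theta$ we then have
$$(\theta\cdot\varphi^p)/V=\int\theta\operatorname{MA}(\varphi)+\nabla_\Theta E(\varphi)+\operatorname{tr}_P\Theta\cdot E(\varphi).\tag{2.1}$$
If $\varphi\le0$, we call $e(\varphi)=-E(\varphi)$ its *size*.

**Definition 2.3** (Filtrations, [BJ2]). Filtrations $\chi$ of section rings are multiplicative and linearly bounded. We write $\chi(s)$ for the weight of $s$, and $\chi+c$ adds $kc$ in degree $k$. The volume $\operatorname{vol}\chi$ is the limit of the mean weight in degree $k$, divided by $k$. The distance $d_1(\chi,\chi')$ is defined likewise from $|\chi-\chi'|$ in a common diagonalizing basis. Put $\bar d_1(\chi,\chi')=\inf_cd_1(\chi+c,\chi')$.

The degree $k$ parts of $\chi$ define FS metrics, which increase under divisibility and whose energies tend to $\operatorname{vol}\chi$. We call their limit *the metric of $\chi$*. Its intersection numbers are defined as monotone limits, and our inequalities for FS metrics pass to these limits. An FS metric $\varphi$ is the metric of the filtration $s\mapsto\inf_v(v(s)+k\varphi(v))$.

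**Definition 2.4** (Fibrations). A *flat fibration* $f:(X,H)\to(B,L)$ is a flat morphism of normal projective varieties with $f_*\mathcal O_X=\mathcal O_B$, where $H$ is $f$-ample. After scaling, $L$ is very ample. Let $n\ge1$ and $m\ge1$ be the dimensions of $B$ and of the generic fiber $F$. Put $N=n+m$ and $d=(H|_F^m)$. On $B$ we use $\deg=(c_1\cdot L^{n-1})/(L^n)$.

Put $P_j=H+jL$, and fix $j_0$ with $P_{j_0}$ ample. Using the Deligne pairing (see [BE, Appendix]), define
$$\Lambda_j=\frac{\langle P_j,\dots,P_j\rangle_{X/B}}{(m+1)d}=\Lambda_0+jL .$$

By flattening, an FS metric $\varphi$ on $P_j$ is represented by a flat morphism $\pi:(\mathcal X,\mathcal L)\to\mathcal B$ of compactified test configurations. Here $\mathcal L$ is $\pi$-ample, and $\mathcal B$ is normal and dominates $B\times\mathbb P^1$. The Deligne pairing of $\mathcal L$, divided by $(m+1)d$, is a metric $\lambda_\varphi$ on $\Lambda_j$. It is FS, because the resultants of linear combinations of the generating sections generate the pairing. It is increasing in $\varphi$, and for metrics pulled back from $B$,
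$$\lambda_{\varphi+\theta}=\lambda_\varphi+\theta,\qquad(\theta_1\cdots\theta_n\cdot\varphi^{m+1})=(m+1)d\,(\theta_1\cdots\theta_n\cdot\lambda_\varphi).$$

A filtration on $P_j$ with metric $\varphi$ spans over $\mathbb C(B)$ a filtration of $\bigoplus H^0(F,kH)$. We call it the *generic part*. Its volume is $\sup\lambda_\varphi$.

A valuation $v$ is *horizontal* if it is trivial on $\mathbb C(B)$. Let $S_F(v)$ and $T_F(v)$ be its expected and maximal vanishing orders on $(F,H)$. For divisorial $v$ we have the standard bounds
$$T_F/(m+1)\le S_F\le mT_F/(m+1).\tag{2.2}$$

Let $C\subset B$ be the intersection of $n-1$ very general members of $|L|$. For rational $R>j_0$, let $S^C_R(v)$ be the volume of the filtration $H^0(C,F^t_v\mathcal E_k|_C\otimes kRL)$ on $(f^{-1}C,P_R)$. Put
$$W_R(v)=\deg\Lambda_R\cdot\big(S_F(v)-S^C_R(v)\big).$$

**Definition 2.5** (Stability). Let $f$ be a flat Fano fibration, and put
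$$\beta_j(\mu)=\int A\,d\mu+\nabla_{K_X+\Delta}\|\mu\|_{P_j},$$
where $\nabla$ is the derivative in the polarization. For $\mu=\operatorname{MA}(\varphi)$ this is the non-Archimedean Mabuchi functional.

We call $f$ *uniformly adiabatically K-stable* if there is $\sigma>0$ such that
$$\beta_j(\mu)\ge\frac\sigma j\|\mu\|_{P_j}$$
for all $j\gg0$ and all divisorial $\mu$. This is the definition of [Ha2], with divisorial measures in place of test configurations. The inequality then holds for all measures of finite energy [BJ3].

Put $K_f=-\Lambda_0$. For a divisorial valuation $w$ on $B$, put
$$A_f(w)=\inf\{A(v)+\varphi(v)-\lambda_\varphi(w)\},$$
where $v$ runs over divisorial valuations extending $w$, and $\varphi$ over FS metrics on all $P_j$. The base is *uniformly K-stable* if there is $\sigma>0$ such that
$$\int A_f\,d\nu+\nabla_{K_f}\|\nu\|_L\ge\sigma\|\nu\|_L$$
for all divisorial $\nu$. Uniform K-stability of a pair is understood in the same sense.

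## 3. Review of basic results on energy and filtrations

Let $\|\Theta\|_P$ be the least $c$ such that $cP\pm\Theta$ are nef. In the next theorem, the exponent $\alpha\in(0,1)$ and the implicit constants depend only on $p$.

**Theorem 3.1** ([BJ1], [BJ3, §§1–2, Theorem 2.15]). *Consider nonpositive FS metrics of size at most $e$ and measures of energy at most $e$.*

1. *We have $J_{\operatorname{MA}\varphi}(\psi)\approx I(\varphi,\psi)$, $I(\varphi,\psi)\lesssim J_\mu(\varphi)+J_\mu(\psi)$ and $J_\mu(\varphi)\lesssim J_\mu(\psi)+I(\varphi,\psi)$. If $\varphi\le\psi$, then $I(\varphi,\psi)\lesssim E(\psi)-E(\varphi)$.*
2. *If the classes of $\varphi_0,\dots,\varphi_p$ lie between $c^{-1}P$ and $cP$, then $|(\varphi_0\cdots\varphi_p)|\le C(p,c)Ve$.*
3. *We have $|J(\varphi)-J(\psi)|\lesssim I(\varphi,\psi)^\alpha e^{1-\alpha}$. For $\|\Theta\|_P\le1$,*
$$\Big|\int\psi\,(d\mu-\operatorname{MA}\varphi)\Big|+\big|\nabla_\Theta\|\mu\|_P-\nabla_\Theta E(\varphi)\big|\lesssim J_\mu(\varphi)^\alpha e^{1-\alpha}.$$
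4. *The function $P\mapsto\|\mu\|_P$ is $C^1$ and homogeneous of degree one, and $|\nabla_\Theta\|\mu\|_P|\lesssim\|\Theta\|_P\|\mu\|_P$. For small $\|\Theta\|_P$,*
$$\|\mu\|_{P+\Theta}=\|\mu\|_P+\nabla_\Theta\|\mu\|_P+O(\|\Theta\|_P^{1+\alpha})\|\mu\|_P .$$

Next, let $Y'=\{z=0\}$ be a normal prime Cartier divisor on $Y$, with $P-sY'$ ample for $0\le s<a$. Let $\varphi$ be the metric of $\chi$. For rational $s$, the rule $g\mapsto\chi(z^{ks}g)$ is a filtration on $P-sY'$. Its metric $\varphi^{(s)}$ is the *remainder*. The metric $\varphi_s$ of the quotient filtration on $(Y',P-sY')$ is the *slice*.

**Lemma 3.2** (cf. [AZ, §2]). *Slices and remainders are superadditive: $(\varphi+\psi)_{s+t}\ge\varphi_s+\psi_t$, and likewise for remainders. If $P-aY'$ is ample, then*
$$(\varphi^{p+1})=(p+1)\int_0^a(\varphi_s^p)\,ds+\big((\varphi^{(a)})^{p+1}\big).$$
*If $P-aY'$ is not big, the same formula holds without the last term.*

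*Proof.* Superadditivity follows by multiplying sections. For the formula, take the Okounkov body of a flag starting with $Y'$. Then $(\varphi^{p+1})/(p+1)!$ is the integral of the concave transform of $\chi$ [BC]. Its restrictions to the slices of the body are the transforms of the quotient filtrations [LM]. Now apply Fubini's theorem. ∎

In particular, $\varphi_s$ is concave in $s$. By multilinearity, the intersection numbers built from it are locally Lipschitz in $s$, so they extend to real $s$. All integrals of slices are understood in this way.

**Lemma 3.3.** *Let $u$ be a filtration on $(F,H)$, and let $v$ be a valuation with $T_F(v)<\infty$. Then $u\le v+c+2^{m+3}d_1(u,v+c)$ for every $c$.*

*Proof.* We may assume $c=0$. Suppose that a section $s$ of degree $k$ has $u(s)-v(s)=\eta k$ with $\eta>4d_1(u,v)$. In a large divisible degree $l$, take a common diagonalizing basis. At least half of its vectors satisfy $u-v\ge-\eta l/2$, and so does their span $U$.

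Since $v$ is a valuation, $u-v\ge\eta l/2$ on $s^{l/k}U$. This subspace meets the span of the diagonalizing vectors of degree $2l$ with $u-v<\eta l/2$ only in zero. Hence $d_1(u,v)\ge2^{-m-1}\eta/4$. ∎

## 4. An asymptotic Bogomolov inequality

In this section $f$ is any flat fibration. Write $P=P_j$, $\Lambda=\Lambda_j$, $V=(P^N)$ and $V_0=\binom Nmd\,(\Lambda^n)$. Since $f_*(P-\Lambda)^{m+1}\equiv0$, expanding in powers of $\Lambda$ gives
$$V=V_0(1+O(j^{-2})),\qquad\operatorname{tr}_P\Lambda=n+O(j^{-2}).\tag{4.1}$$

For an FS metric $\varphi\le0$ on $P$, write $\lambda=\lambda_\varphi$ and define
$$q(\varphi)=\frac1{V_0}\Big((\lambda\cdot\varphi^N)-\frac{n+1}{N+1}(\varphi^{N+1})\Big),\qquad\tau(\varphi)=\sup\varphi-\sup\lambda .$$
For horizontal $v$, put
$$g(\varphi,v)=S_F(v)+\varphi(v)-\sup\lambda .$$
The generic part $u$ of $\varphi$ satisfies $u\le v+c$ exactly when $\varphi(v)\le c$. Together with Lemma 3.3, this gives
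$$\bar d_1(u,v)\le g(\varphi,v)\le C\bar d_1(u,v),\qquad\tau(\varphi)\le T_F(v)-S_F(v)+g(\varphi,v).\tag{4.2}$$

A *bounded sequence* is a sequence of FS metrics $\varphi\le0$ on $P_j$, with $j\to\infty$ and $e(\varphi)$ bounded. We omit the index of the sequence.

**Theorem 4.1.** *Let $\varphi$ be a bounded sequence. Let $v$ be a sequence of horizontal divisorial valuations with $T_F(v)$ bounded and $g(\varphi,v)\to0$. Then for every rational $R>j_0$,*
$$j\,q(\varphi)\ge2n\,W_R(v)-o(1).$$

### 4.1. Slicing the fibers

We first prove a rough estimate.

**Proposition 4.2.** *There is a constant $C$, depending only on the fibration, with the following properties.*

1. *For $j\gg0$ and $\varphi\le0$, we have $e(\lambda)\le(1+C/j)e(\varphi)$ and $q(\varphi)\ge-Ce(\varphi)/j$.*
2. *If $\varphi$ is a bounded sequence with $q(\varphi)\to0$, then $E(\varphi)-E(\lambda)\to0$ and $jq(\varphi)\ge-C\tau(\varphi)-o(1)$.*
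3. *In that case $\nu=f_*\operatorname{MA}(\varphi)$ satisfies $J_\nu(\lambda)\to0$. Moreover, $\nabla_\Theta E(\varphi)=\nabla_\Theta\|\nu\|_L+o(1/j)$ for every fixed class $\Theta$ on $B$.*

The inequality in (2) therefore holds for every bounded sequence, because $jq\to+\infty$ along any subsequence where $q$ stays away from zero.

*Proof. Step 1: a finite multisection.* Choose $l>n$ such that $lP_{j_0}$ is at least the $(n+1)$-st power of a very ample line bundle. Containing a given curve then imposes more than $n$ conditions on $|lP_{j_0}|$. Hence $m$ general members cut out a normal variety $Z$ that is finite over $B$.

Slice $\varphi$ successively along these members. After rescaling the parameters, we get metrics $\varphi_x$ on $P_x=(P-|x|P_{j_0})|_Z$. Here $x$ lies in the standard $m$-simplex and $|x|=\sum x_i$.

Let $\mathbb E$ be the average over this simplex. Let $[\cdots]$ denote intersection numbers on $Z$ divided by $(\Lambda|_Z^n)$. By Lemma 3.2, for an FS metric $\theta$ on $B$ and rational $t\ge0$,
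$$\frac{((\varphi+t\theta)^{N+1})}{V_0}\ge\frac{N+1}{n+1}\,\mathbb E[(\varphi_x+t\theta)^{n+1}].\tag{4.3}$$
Both sides are polynomials of degree at most $n+1$ in $t$, with the same coefficients of $t^0$ and $t^{n+1}$. Letting $t\to0$ and $t\to\infty$, we get
$$(\theta\cdot\varphi^N)/V_0\ge\mathbb E[\theta\cdot\varphi_x^n],\qquad\mathbb E[\theta^n\cdot(\lambda-\varphi_x)]\ge0.\tag{4.4}$$

Put $b_x=[(\lambda-\varphi_x)\lambda^n]$ and $h_x=[(\lambda-\varphi_x)(\varphi_x^n-\lambda^n)]$. Then
$$q(\varphi)=\gamma+\mathbb Eb_x+\mathbb Eh_x,\qquad\gamma:=(\lambda\cdot\varphi^N)/V_0-\mathbb E[\lambda\cdot\varphi_x^n].\tag{4.5}$$
By (4.4), $\gamma\ge0$ and $\mathbb Eb_x\ge0$.

*Step 2: estimates on $Z$.* Since $L|_Z$ is ample, $\|P_x-\Lambda\|_\Lambda=O(1/j)$. Thus for a suitable constant $c$, we may regard $\tilde\varphi_x=\varphi_x/(1+c/j)$ as a limit of FS metrics on $\Lambda|_Z$. Put
$$I_x=I(\lambda,\tilde\varphi_x),\qquad y_x=E(\varphi_x)-E(\lambda),\qquad e_x=e(\varphi_x)+e(\lambda).$$
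By Theorem 3.1(2), replacing $\varphi_x$ by $\tilde\varphi_x$ changes the brackets by $O(e_x/j)$. Hence
$$h_x=I_x+O(e_x/j),\qquad-y_x=b_x+J_{\operatorname{MA}\lambda}(\tilde\varphi_x)+O(e_x/j).\tag{4.6}$$
Also $\mathbb EE(\varphi_x)=(1+O(1/j))E(\varphi)$, by (4.3) at $t=0$. Now (1) follows from (4.5) and (4.6).

We need a finer bound for $h_x$. Let $\theta,\psi\le0$ be FS metrics on classes $\Theta,\Psi$ within $O(1/j)$ of $\Lambda|_Z$. Put $\mu=\operatorname{MA}(\psi)$. By the definition of the energy,
$$\int(\theta-\psi)\,d\mu\ge E(\theta)-E(\psi)-\|\mu\|_\Theta+\|\mu\|_\Psi .$$
Thus (2.1) and Theorem 3.1(4) give
$$[(\theta-\psi)\psi^n]\ge[\Psi^n](E(\theta)-E(\psi))+([\Theta^n]-[\Psi^n])E(\psi)-Cj^{-1-\alpha}e(\psi).$$
Apply this to $(\lambda,\varphi_x)$ and to $(\varphi_x,\lambda)$, and add. We obtain
$$h_x\ge2(1-[P_x^n])y_x-Cj^{-1-\alpha}e_x\ge-Cj^{-1}|y_x|-Cj^{-1-\alpha}e_x.\tag{4.7}$$

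*Step 3: proof of (2).* By (4.5) and (4.6), each of $\gamma$, $\mathbb Eb_x$, $\mathbb EI_x$ and $\mathbb Ey_x$ tends to zero. In particular $E(\varphi)-E(\lambda)\to0$.

Theorem 3.1(3) and Hölder's inequality give $\mathbb E|J(\tilde\varphi_x)-J(\lambda)|\to0$. Since $\sup\varphi_x\le\sup\varphi$, we get $\mathbb E\max(y_x,0)\le\tau(\varphi)+o(1)$. Hence $\mathbb E|y_x|\le2\tau(\varphi)+o(1)$, and (4.7) proves (2).

*Step 4: proof of (3).* For a metric $\theta$ on $B$, put
$$\ell(\theta)=(\theta\cdot\varphi^N)/V-[\theta\cdot\lambda^n].$$
Let $\theta\le0$ be FS, of bounded size, on a class between $\Lambda/2$ and $2\Lambda$. By (2.1), Theorem 3.1 and Step 3, we have $\mathbb E[\theta\varphi_x^n]-[\theta\lambda^n]\to0$ uniformly in $\theta$. Thus $\ell(\theta)\ge-o(1)$ by (4.4), and $\ell(\lambda)\to0$ because $\gamma\to0$.

If $\theta$ is such a metric on $\Lambda$, then
$$\Big(E(\theta)-\int\theta\,d\nu\Big)-\Big(E(\lambda)-\int\lambda\,d\nu\Big)=-J_{\operatorname{MA}\lambda}(\theta)-\ell(\theta)+\ell(\lambda)\le-J_{\operatorname{MA}\lambda}(\theta)+o(1).$$
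The left side is concave and translation invariant in $\theta$, and vanishes at $\lambda$. It is negative where $1\le J_{\operatorname{MA}\lambda}\le2$, hence also beyond this region. So it is at most $o(1)$ for all $\theta$, which means $J_\nu(\lambda)\to0$.

It follows that $\ell(\Lambda)=\ell(\lambda)-\int\lambda\,(d\nu-\operatorname{MA}\lambda)\to0$. For a small fixed $\epsilon>0$ we have $\ell(\Lambda\pm\epsilon j\Theta)\ge-o(1)$. Hence $\ell(j\Theta)\to0$. Since $\operatorname{tr}_P(j\Theta)-\operatorname{tr}_\Lambda(j\Theta)\to0$, we get
$$j\nabla_\Theta E(\varphi)=j\nabla_\Theta E(\lambda)+o(1)=j\nabla_\Theta\|\nu\|_L+o(1),$$
using Theorem 3.1(3) and (4). ∎

**Remark 4.3.** Taking $\varphi=0$ in (4.3) shows that a set of FS metrics of bounded size on $B$ pulls back to a set of bounded size on a suitable fixed ample class of $X$.

### 4.2. Slicing the base

Assume $n\ge2$, and let $D\in|L|$ be general. From now on, $\varphi_s$ and $\lambda_s$ denote slices along $X_D=f^{-1}D$ and $D$. Let $u_s$ be the generic part of $\varphi_s$ over $D$.

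**Lemma 4.4.** *For rational parameters in $[0,j-j_0)$, the following hold.*

1. *$\lambda_s\ge\lambda_{\varphi_s}$ and $\lambda^{(s)}\ge\lambda_{\varphi^{(s)}}$.*
2. *$2\sup\lambda_s\ge\operatorname{vol}u_{s-h}+\operatorname{vol}u_{s+h}+\bar d_1(u_{s-h},u_{s+h})$ for $h>0$.*
3. $\displaystyle q(\varphi)\ge\int_0^a\frac{n(\Lambda_{j-s}^{n-1}\cdot L)}{(\Lambda_j^n)}\,q(\varphi_s)\,ds+\frac{(\Lambda_{j-a}^n)}{(\Lambda_j^n)}\,q(\varphi^{(a)}).$

*Proof.* (1) Let $z$ be an equation of $D$. An FS approximation of $\varphi^{(s)}$ is given by sections $g_a$ with weights $\chi(z^{ks}g_a)$. Their resultants define its Deligne pairing. The resultant has degree $k^md$ in each argument. Hence these resultants, multiplied by $z^{(m+1)dk^{m+1}s}$, have at least the same weights for $\lambda$. This proves the second inequality. The first follows because resultants commute with restriction to $D$.

(2) In degree $k$, diagonalize $u_{s-h}$ and $u_{s+h}$ simultaneously. Give the weight $u_{s-h}$ to the half of the basis on which $u_{s-h}-u_{s+h}$ is largest. Give the weight $u_{s+h}$ to the other half. If $2M$ denotes the right side of (2), the total weight is at least $kr_k(M-o(1))$.

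Each basis vector is a $\mathbb C(D)$-linear combination of leading terms of global sections, which vanish to order $k(s\mp h)$ along $X_D$ and have at least the assigned weight. By multilinearity, some wedge product of $r_k$ such sections has nonzero leading term. It vanishes along $D$ to order exactly $kr_k(s+o(1))$. Its weight for the metric $\det\pi_*\mathcal O(k\mathcal L)$ is at least $kr_k(M-o(1))$. Non-normality of $\mathcal X$ only changes the weight of each section by $O(1)$.

The Knudsen–Mumford expansion [BE, Appendix] says that $\det\pi_*\mathcal O(k\mathcal L)-kr_k\lambda$ is a polynomial in $k$ of degree at most $m$, with metrics as coefficients. So for a suitable fixed FS metric $\zeta$, the metric
$$\lambda+k^{-1}\zeta-(kr_k)^{-1}\det\pi_*\mathcal O(k\mathcal L)$$
is FS and uniformly $O(1/k)$. Therefore $\sup(\lambda+k^{-1}\zeta)_{s+o(1)}\ge M-o(1)$.

The function $(t,s')\mapsto\sup(\lambda+t\zeta)_{s'}$ is defined by maximal weights of sections, also for small negative $t$. It is finite and concave near $(0,s)$, hence continuous there. Let $k\to\infty$.

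(3) Apply Lemma 3.2 to $\varphi+t\lambda$, cut at $(1+t)a$. By (1),
$$((\varphi+t\lambda)^{N+1})\ge(N+1)(1+t)\int_0^a((\varphi_s+t\lambda_{\varphi_s})^N)\,ds+((\varphi^{(a)}+t\lambda_{\varphi^{(a)}})^{N+1}),$$
with equality at $t=0$. Differentiate at $t=0$, and subtract $n+1$ times the equality. This gives (3), since $N\binom{N-1}m=n\binom Nm$. ∎

*Proof of Theorem 4.1.* We use induction on $n$.

*The case $n=1$.* We may assume that $\mathcal B$ is a smooth surface. Put $\mathcal V=\pi_*\mathcal O(k\mathcal L)$, and let $\operatorname{disc}=c_1^2-2\operatorname{rk}\cdot\operatorname{ch}_2$. By Riemann–Roch,
$$q(\varphi)\,(\Lambda\cdot B)=\lim_k\frac{\operatorname{disc}\mathcal V}{k^2r_k^2}.$$

At the generic point of the strict transform $B_0$ of $B\times\{0\}$, the bundle $\mathcal V$ defines a filtration $G^t$ of $\mathcal E_k$ by subbundles. Its volume is $\sup\lambda$, and $G^t\subset F_v^{t-k\varphi(v)}\mathcal E_k$.

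Refine $G^t$ by Harder–Narasimhan filtrations, and extend the result to $\mathcal V$ by saturation. We get torsion-free quotients $\mathcal G_i$, semistable on the general fiber of $\mathcal B\to\mathbb P^1$. Let their ranks be $p_ir_k$, their weights $\chi_i$, and their slopes on that fiber $\mu_i$. Put $\bar\mu=\sum p_i\mu_i$ and $\bar\chi=\sum p_i\chi_i$.

By Bogomolov's theorem [HL, Theorem 7.3.3], a sheaf of negative discriminant has a subsheaf whose slope difference lies in the positive cone. Such a subsheaf would destabilize on the general fiber. Hence $\operatorname{disc}\mathcal G_i\ge0$, and so
$$\frac{\operatorname{disc}\mathcal V}{r_k^2}\ge-\sum p_i\eta_i^2,\qquad\eta_i=\frac{c_1(\mathcal G_i)}{p_ir_k}-\frac{c_1(\mathcal V)}{r_k}.$$

The class $\eta_i$ is the sum of a class of degree $\mu_i-\bar\mu$ pulled back from $B$ and a divisor supported on the central fiber. This divisor has coefficient $\chi_i-\bar\chi$ along $B_0$, and its square is nonpositive. Therefore
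$$q(\varphi)\deg\Lambda\ge2\limsup_k\frac{-\sum p_i(\mu_i-\bar\mu)\chi_i}{k^2}=2\limsup_k\frac1{k^2r_k}\int\Big(\frac{\deg\mathcal E_k}{r_k}\operatorname{rk}G^t-\deg G^t\Big)dt .$$

Now bound the Euler characteristic of $G^t\otimes kRL$ by $h^0$, and use $G^t\subset F_v^{t-k\varphi(v)}\mathcal E_k$. The last expression is then at least
$$2\deg\Lambda_R\big(\sup\lambda-\varphi(v)-S^C_R(v)\big)=2W_R(v)-2\deg\Lambda_R\cdot g(\varphi,v).$$
Since $\deg\Lambda=j+O(1)$, this case follows.

*The case $n\ge2$.* Passing to a subsequence, we may assume that $jq(\varphi)$ is bounded above and that $W_R(v)$ tends to a limit $\omega$. Then $q(\varphi)\to0$.

Choose $D$ very general for the whole sequence. By Bertini's theorem, each $v$ induces a horizontal divisorial valuation on $X_D$, again denoted $v$. Restriction to $D$ preserves $S_F$, $T_F$, $W_R$, $\varphi(v)$, $\sup\varphi$ and $\sup\lambda$. Fix a small rational $\delta>0$, and write $s=jt$.

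The sizes $e(\varphi_s)$ are uniformly bounded for $t\le1-\delta/2$. Indeed, $e(\varphi_0)$ is bounded by Theorem 3.1(2). By Lemma 3.2, the size is bounded for some $t\in[1-\delta/2,1-\delta/4]$. Concavity and Theorem 3.1(2) give the bound in between. The remainders also have bounded size, by Lemma 3.2.

**Claim.** *We have $\bar d_1(u_s,u_0)\to0$ uniformly for $t\in[0,1-\delta]$.*

Put $\Phi(t)=\sup\lambda_s$ and $\Psi(t)=\sup\lambda_{\varphi_s}=\operatorname{vol}u_s$. Both functions are concave and maximal at $0$. They are uniformly bounded on $[0,1-\delta/2]$, hence uniformly Lipschitz on $[0,1-\delta]$.

Apply Lemma 3.2 to $\varphi$ and $\lambda$, cut at $j(1-\delta/2)$. It expresses $E(\varphi)$ and $E(\lambda)$ as averages of the energies of their slices and remainders, with asymptotically equal weights. By Lemma 4.4(1) and Proposition 4.2(1),
$$E(\lambda_s)\ge E(\lambda_{\varphi_s})\ge E(\varphi_s)-o(1),$$
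and the same holds for the remainders. Since $E(\lambda)-E(\varphi)\to0$, we get
$$\int_0^{1-\delta/2}\big(E(\lambda_s)-E(\lambda_{\varphi_s})\big)dt\to0.$$
By Theorem 3.1(1) and (3), $\Phi-\Psi\to0$ in $L^1$. The convergence is therefore uniform on $[0,1-\delta]$.

Divide $[0,t]$ into $M$ equal intervals, apply Lemma 4.4(2) to each, and add. The second differences of the concave Lipschitz function $\Phi$ sum to at most $C_\delta/M$. Hence
$$\bar d_1(u_0,u_s)\le C_\delta/M+2M\sup_{[0,1-\delta]}(\Phi-\Psi).$$
Letting $j\to\infty$ and then $M\to\infty$ proves the claim.

By the claim and (4.2), $g(\varphi_s,v)\to0$ uniformly. The induction hypothesis applies to FS approximations of any sequence of such slices. So, uniformly for $t\le1-\delta$,
$$(j-s)\,q(\varphi_s)\ge2(n-1)\omega-o(1).$$

It remains to treat the remainder at $a=j(1-\delta)$. The maximal weight of sections of normalized order $s$ along $X_D$ is concave in $s$ and maximal at $0$. Hence $\sup\varphi^{(a)}=\sup\varphi_a$. Also $\sup\lambda_{\varphi^{(a)}}\ge\sup\lambda_{\varphi_a}$. By (4.2),
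$$\tau(\varphi^{(a)})\le\tau(\varphi_a)\le T_F(v)+o(1).$$
Proposition 4.2 now gives $(j-a)q(\varphi^{(a)})\ge-C-o(1)$, with $C$ independent of $\delta$. By Lemma 4.4(3),
$$\liminf jq(\varphi)\ge2(n-1)\omega\int_0^{1-\delta}n(1-t)^{n-2}dt-C\delta^{n-1}.$$
Let $\delta\to0$. ∎

## 5. K-stability of Fano fibrations

**Theorem 5.1.** *A flat Fano fibration is uniformly adiabatically K-stable if and only if it is slope stable and its base is uniformly K-stable.*

We use the following results.

* The geometric generic fiber is K-semistable if and only if $A\ge S_F$ on horizontal divisorial valuations [Zh]. The inequality then holds for all horizontal valuations [BlJ].
* On a K-semistable log Fano pair, a valuation with $A=S<\infty$ has a finitely generated associated graded ring [LXZ, Theorem 1.1].
* On a polarized klt pair, for each $\epsilon>0$ and all sufficiently divisible $k$, we have $S\le S_k+\epsilon A$ for all valuations [BL, Theorem 5.13]. Here $S_k$ is the mean vanishing order in degree $k$, divided by $k$.

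**Lemma 5.2.** *Suppose that $F$ is K-semistable and $v$ is special. Then the limit (1.1) exists, and $W_R(v)=W(v)$ for $R\gg0$. Moreover,*
$$\|\delta_v\|_{P_j}\ge S_F(v)-\frac{nW(v)+o(1)}j .$$

*Proof.* An extension $\bar v$ to the geometric generic fiber satisfies $S_F(v)\le S(\bar v)\le A(v)$, so these numbers agree. All extensions are thus at $d_1$-distance zero, and they coincide by Lemma 3.3. Hence the filtration of $\bar v$ descends to that of $v$, which is finitely generated.

It follows that for some $R_0$, all the sheaves $F^t_v\mathcal E_k\otimes kR_0L$ are generically generated by global sections. Fix $R>R_0$. For $k\gg0$, the sheaves $F^t_v\mathcal E_k|_C\otimes kRL$ are then globally generated and have no $H^1$. Riemann–Roch on $C$ gives the first assertion.

Let $\varphi_k$ be the metric defined by generators of the sheaves $F^t_v\mathcal E_k$, with the real weights $t$. It is a uniform limit of FS metrics on $P_j$ for $j\gg0$. We have $\varphi_k(v)\le0$, and $\sup\lambda_{\varphi_k}=S_F(v)$ by finite generation.

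Expanding intersection numbers, we find a constant $w_k$ such that the energy of $\varphi_k$ is
$$S_F(v)-\frac{w_k}{\deg\Lambda_R}\ \text{ on }(f^{-1}C,P_R),\qquad S_F(v)-\frac{nw_k}j+O(j^{-2})\ \text{ on }(X,P_j).$$
By global generation on $C$, the first energy tends to $S^C_R(v)$ as $k\to\infty$. So $w_k\to W(v)$. The second energy is at most $\|\delta_v\|_{P_j}$. ∎

### 5.1. Sufficiency

**Lemma 5.3.** *Let $\varphi\le0$ be an FS metric on $P_j$, and let $\epsilon\in(0,1)$ be rational. Let $c$ be a rational number less than the infimum of $A+\varphi$ over horizontal divisorial valuations. Then there are an integer $l\in[j,j+n+1]$ and a nonzero $s\in H^0(B,lL)$ such that*
$$\log|s|+c\le A+(1-\epsilon)\varphi$$
*on all divisorial valuations of $X$.*

*Proof.* Write $\varphi=k^{-1}\max(\log|s_a|+\chi_a)$ with integers $\chi_a\le0$. On $X\times\mathbb A^1_t$ put $\mathfrak a=\sum t^{-\chi_a}(s_a)$. Consider the fractional multiplier ideal
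$$\mathcal J=\mathcal J\big(X\times\mathbb A^1,\Delta\times\mathbb A^1;\ \mathfrak a^{(1-\epsilon)/k}\,t^{1+c}\big),$$
and let $\mathcal J_0\subset\mathcal O_X$ be its part of degree zero in $t$. Testing on the Gauss extensions of valuations of $X$ shows two things. Sections of $\mathcal J_0$ satisfy the required inequality, and $\mathcal J_0$ is trivial on $F$.

For $l\ge j$, the class $lL-(K_X+\Delta)-(1-\epsilon)P_j=(l-j)L+\epsilon P_j$ is ample. By Nadel vanishing, $h^0(X,\mathcal J_0\otimes lL)$ is then an Euler characteristic. This is a polynomial in $l$ of degree at most $n$, and it is nonzero because $f_*\mathcal J_0\neq0$. It cannot vanish at $n+1$ consecutive integers. ∎

**Proposition 5.4.** *Suppose that $F$ is K-semistable. Let $v_i$ be horizontal divisorial valuations such that $A(v_i)$ and $S_F(v_i)$ tend to the same number $a>0$. If $\limsup_iW_R(v_i)\le0$ for every rational $R>j_0$, then there is a special valuation $v$ with $W(v)\le0$.*

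*Proof.* Let $\Omega$ be an ultrapower of $\mathbb C$ for a nonprincipal ultrafilter on the indices $i$. Limits below are taken along this ultrafilter. The field $\Omega$ is isomorphic to $\mathbb C$ over a countable field of definition of our data. So it suffices to find $v$ on $X_\Omega$.

A section over $\Omega$ of a fixed line bundle is a sequence $(s_i)$. Put $v((s_i))=\lim v_i(s_i)$. This is finite for nonzero sections, since $v_i(s_i)\le CA(v_i)$. It defines a horizontal valuation.

Every log resolution over $\Omega$ comes from a sequence of log resolutions. The log discrepancy is the supremum of the log discrepancies of the monomial retractions [JM]. Hence $A(v)\le a$.

Fix $R$, $k$ and $t$. By the Grauert–Mülich–Maruyama theorem [HL, Corollary 3.1.6], restriction to $C$ raises the maximal slope of a torsion-free sheaf by at most a constant depending on its rank. So there is $c=c(R,k)$ with the following property. If $G_i$ is the part of the Harder–Narasimhan filtration of $F^t_{v_i}\mathcal E_k$ with slopes at least $-c$, then
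$$H^0(C,G_i|_C\otimes kRL)=H^0(C,F^t_{v_i}\mathcal E_k|_C\otimes kRL).$$

The $G_i$ are saturated in $\mathcal E_k$ and have slopes bounded below. They form a bounded family by Grothendieck's lemma [HL, Lemma 1.7.9]. Thus they are generated by sections of one fixed twist, and define a subsheaf $G\subset F^t_v\mathcal E_k$ over $\Omega$.

The value of $h^0$ on a general curve is constructible in a bounded family. Therefore
$$h^0(F^t_v\mathcal E_k|_C\otimes kRL)\ge\lim h^0(F^t_{v_i}\mathcal E_k|_C\otimes kRL).$$
Integrate in $t$, and apply $S\le S_k+\epsilon A$ to the $v_i$ on $f^{-1}C$. Letting $k\to\infty$ and $\epsilon\to0$, we get
$$S^C_R(v)\ge\lim S^C_R(v_i)\ge a .$$

Choose $c'$ such that $H-c'L$ is not pseudoeffective on $f^{-1}C$. Then
$$h^0(F^t_v\mathcal E_k|_C\otimes kRL)\le k(R+c')(L^n)\operatorname{rk}F^t_v\mathcal E_k .$$
Letting $R\to\infty$ gives $S_F(v)\ge a$. Thus $S_F(v)\ge a\ge A(v)\ge S_F(v)$, so $v$ is special and $W_R(v)\le0$ for all $R$. Apply Lemma 5.2. ∎

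*Proof of the "if" part of Theorem 5.1.*

*Step 1: $A_f\ge0$.* For $\nu_t=(1-t)\delta_{\rm triv}+t\delta_w$, we have $\|\nu_t\|_L=o(t)$ by Theorem 3.1(3). Also $A_f(v_{\rm triv})\le0$. Applying the stability of the base to $\nu_t$ and letting $t\to0$ gives $A_f(w)\ge0$.

*Step 2: decomposition of $\beta_j$.* Suppose that the assertion fails. After scaling, there is a sequence of divisorial measures $\mu$, with $j\to\infty$, such that
$$1\le\|\mu\|_{P_j}\le2,\qquad j\beta_j(\mu)\le o(1).$$

We have $K_X+\Delta=(\Lambda-P)+K_f$. By (2.1) and (4.1), every FS metric $\varphi\le0$ satisfies
$$\beta_j(\operatorname{MA}\varphi)=\int(A+\varphi-\lambda)\operatorname{MA}(\varphi)+\nabla_{K_f}E(\varphi)+q(\varphi)+O(j^{-2})e(\varphi).$$

For each $j$, choose $\varphi$ with $\sup\varphi=0$ and $J_\mu(\varphi)$ as small as we like. Then $e(\varphi)=J(\varphi)$ lies between two positive constants. By Theorem 3.1(3), we can arrange that
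$$\beta_j(\mu)=\int(A+\varphi-\lambda)\,d\mu+\nabla_{K_f}E(\varphi)+q(\varphi)+o(1/j).\tag{5.1}$$
By the same estimate and Remark 4.3, we can also arrange that $\nu=f_*\mu$ may replace $f_*\operatorname{MA}(\varphi)$ in Proposition 4.2(3).

The integral in (5.1) is at least $\int A_f\,d\nu\ge0$. The other two terms are at least $-C/j$. Hence all three are $O(1/j)$. Proposition 4.2(3) and the stability of the base now give
$$\sigma\|\nu\|_{jL}+jq(\varphi)\le o(1).\tag{5.2}$$

*Step 3: $\tau(\varphi)$ stays away from zero.* Otherwise, pass to a subsequence with $\tau(\varphi)\to0$. Then $jq(\varphi)\ge-o(1)$, so $\|\nu\|_{jL}\to0$. Since $J_\nu(\lambda)\to0$, we get $J(\lambda)\to0$. But then
$$J(\varphi)=\tau(\varphi)+J(\lambda)+o(1)\to0,$$
which is a contradiction.

*Step 4: almost special valuations.* Let $c_0$ be the infimum of $A+\varphi$ over horizontal divisorial valuations. Then $\sup\lambda\le c_0\le0$. We show that $c_0-\sup\lambda\to0$.

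Apply Lemma 5.3 with $\epsilon=1/j$ and $c>c_0-1/j$. For a suitable constant $C$,
$$\theta=\max\{\lambda,\ (1-C/j)(\log|s|+c)\}$$
is an FS metric on $\Lambda$, with $\lambda\le\theta\le0$. By Step 1, $\lambda\le A+\varphi$. Hence $\theta\le A+\varphi+O(1/j)|\varphi|$.

The integral in (5.1) tends to zero, so $\int(\theta-\lambda)\,d\nu\to0$. Since $J_\nu(\lambda)\to0$, concavity of $E$ gives
$$0\le E(\theta)-E(\lambda)\le\int(\theta-\lambda)\operatorname{MA}(\lambda)\to0 .$$
By Theorem 3.1(1) and (3), $\sup\theta-\sup\lambda\to0$. Thus $c_0-\sup\lambda\to0$.

Choose horizontal divisorial valuations $v$ with $A(v)+\varphi(v)\le\sup\lambda+o(1)$. Both $g(\varphi,v)$ and $A(v)-S_F(v)$ are nonnegative, so both tend to zero.

The distance $d_1(v+\varphi(v),0)$ is bounded. Lemma 3.3, applied to the trivial valuation, bounds $T_F(v)-S_F(v)$ above. By (4.2) and Step 3, this difference is also bounded away from zero. By (2.2), $T_F(v)$ is bounded, and along a subsequence $A(v)$ and $S_F(v)$ tend to some $a>0$.

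*Step 5.* Theorem 4.1 and (5.2) give $\limsup W_R(v)\le0$ for every $R$. Proposition 5.4 then contradicts slope stability. ∎

### 5.2. Necessity

*Proof of the "only if" part of Theorem 5.1.* Fix a measure $\mu$ of finite energy with $a=\int A\,d\mu<\infty$, and put $G(j)=\|\mu\|_{P_j}$. By homogeneity, $\beta_j(\mu)=a-G+jG'$. Hence
$$(G/j)'\ge-a/j^2+\sigma G/j^3 .$$
Put $G_\infty=\limsup G(j)/j$. Integration gives
$$G(j)\le jG_\infty+a-\sigma j\int_j^\infty G(t)\,t^{-3}dt.\tag{5.3}$$

*Slope stability.* Let $\mu=\delta_v$ with $v$ horizontal. Then $G\le T_F(v)$, so $G_\infty=0$. Testing on the metrics $\varphi_k$ from the proof of Lemma 5.2 gives $\liminf G\ge S_F(v)$. By (5.3),
$$G(j)\le A(v)-\frac{\sigma S_F(v)-o(1)}{2j}.$$
Thus $A\ge S_F$, and $F$ is K-semistable. If $v$ is special, Lemma 5.2 gives $nW(v)\ge\sigma S_F(v)/2>0$.

*The base.* Let $\nu=\sum m_i\delta_{w_i}$, and choose real numbers $b_i>A_f(w_i)$. There are extensions $v_i$ of $w_i$ and FS metrics $\varphi_i$ such that
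$$A(v_i)+\varphi_i(v_i)-\lambda_{\varphi_i}(w_i)\le b_i .$$

We can replace all $\varphi_i$ by a single FS metric $\varphi$ on some $P_{j_1}$. Indeed, differences of FS metrics are dense in the continuous functions on $B^{\rm an}$. So there are FS metrics $\theta_i$ on multiples of $L$ such that $\varphi=\max_i(\varphi_i+\theta_i)$ is computed at $v_i$ by its $i$-th term. Moreover $\lambda_\varphi\ge\lambda_{\varphi_i}+\theta_i$. Put $\mu=\sum m_i\delta_{v_i}$.

Let $\theta\le0$ be an FS metric of bounded size on $L$, and put $\psi=\varphi+(j-j_1)\theta$. Expand intersection numbers as in (4.1), using Theorem 3.1(2) and Remark 4.3. Uniformly in $\theta$,
$$E(\psi)=E(\lambda_\psi)+O(1/j)=jE(\theta)+\int(\lambda_\varphi-j_1\theta)\operatorname{MA}(\theta)-\nabla_{K_f}E(\theta)+O(1/j).$$
Use $G(j)\ge E(\psi)-\int\psi\,d\mu$, and let $J_\nu(\theta)\to0$. We obtain
$$G(j)\ge j\|\nu\|_L-\nabla_{K_f}\|\nu\|_L+a-\sum m_ib_i-O(1/j).\tag{5.4}$$

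We claim that $G_\infty\le\|\nu\|_L$. For any FS metric $\psi$ on any $P_j$, the number $\lambda_\psi(w_i)$ is at most the maximum of $\psi$ on the fiber over $w_i$. This maximum is at most $\psi(v_i)+C$, with $C$ independent of $\psi$ and $j$. For trivial $w_i$ we may take $C=T_F(v_i)$. Otherwise this is the uniform bound at a divisorial point for sup-normalized semipositive metrics [BFJ, Theorem 6.1], applied to a resolution of $F$.

Apply this and Proposition 4.2(1) to almost maximizers $\psi$ with $\sup\psi=0$. We get $(1-C/j)G(j)\le\|\nu\|_{\Lambda_j}+C$, which proves the claim.

Thus $G(j)/j\to\|\nu\|_L$, and (5.3) gives
$$G(j)\le j\|\nu\|_L+a-\sigma\|\nu\|_L+o(1).$$
Comparing with (5.4), we get $\sum m_ib_i+\nabla_{K_f}\|\nu\|_L\ge\sigma\|\nu\|_L$. Finally let $b_i$ decrease to $A_f(w_i)$. ∎

## 6. Examples

In this section $B$ is smooth and $\Delta=0$. With $\lambda_{\rm CM}=-f_*(-K_{X/B})^{m+1}$, we have
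$$K_f\equiv K_B+\frac{\lambda_{\rm CM}}{(m+1)d}.$$
The next proposition shows that our condition on the base is the usual twisted one when all fibers are K-semistable.

**Proposition 6.1.** *If the fiber over the generic point of the center of $w$ is a K-semistable Fano variety, then $A_f(w)=A_B(w)$.*

*Proof.* We may assume $w=\operatorname{ord}_E$. Let $X'$ be the base change of $X$ to the valuation ring $\mathcal O_w$, and let $X_E$ be its special fiber. If $v$ extends $w$, then $A(v)=A_B(w)+A_{X',X_E}(v)$. Taking $v=\operatorname{ord}_{X_E}$ and $\varphi=0$ gives $A_f(w)\le A_B(w)$.

Conversely, given $\varphi$, choose an $\mathcal O_w$-basis of $\mathcal E_k$ that is orthogonal for the norm defined by $\pi_*\mathcal O(k\mathcal L)$ at $w$. Let $D_k$ be its basis type divisor. The Knudsen–Mumford expansion gives
$$v(D_k)\ge\lambda_\varphi(w)-\varphi(v)-o(1).$$
The restriction of $D_k$ to $X_E$ is again of basis type. By K-semistability and inversion of adjunction, $(X',X_E+(1-o(1))D_k)$ is lc. Hence $A_{X',X_E}(v)\ge\lambda_\varphi(w)-\varphi(v)$. ∎

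**Theorem 6.2.** *Let $f:X\to B$ be a flat conic bundle between smooth projective varieties, with discriminant $\Gamma$. Then*
$$K_f\equiv K_B+\tfrac14\Gamma,\qquad A_f=A_{B,\frac14\Gamma}.$$
*The special valuations are the positive multiples of $\operatorname{ord}_\Sigma$, where $\Sigma$ is the closure of a rational section, and*
$$W(\operatorname{ord}_\Sigma)=\frac{2(\Sigma^2\cdot L^{n-1})+(\Gamma\cdot L^{n-1})}{6(L^n)}.$$
*Consequently Theorem C holds.*

*Proof.* The formula for $K_f$ follows from $f_*K_{X/B}^2\equiv-\Gamma$.

Over $\mathcal O_w$, diagonalize the conic as $\sum a_ix_i^2=0$. Then $w(\Gamma)=w(a_0a_1a_2)$, and the residue form identifies $-K_{X/B}$ with $\mathcal O(1)$. After a finite extension, the coordinates $y_i=\sqrt{a_i}\,x_i$ define a smooth conic.

Put $\varphi_0=\max\log|y_i|$. Up to a constant, it is the restriction of an FS metric on some $P_j$ to the fiber over $w$. Let $\rho(v)\ge0$ be the distance of $v$ from the Gauss point of the smooth model.

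The residue forms of the two models differ by $\sqrt{a_0a_1a_2}$, and the resultant of $y_0,y_1$ is $a_0a_1a_2$. Hence
$$A(v)+\varphi_0(v)=A_B(w)+\rho(v)-\tfrac12w(\Gamma),\qquad\lambda_{\varphi_0}(w)=-\tfrac14w(\Gamma).$$

By concavity of the energy on the Berkovich line, $(\lambda_\varphi-\lambda_{\varphi_0})(w)-(\varphi-\varphi_0)(v)$ is maximal for the Fubini–Study metric centered at $v$. For that metric it equals $\rho(v)$. So
$$A(v)+\varphi(v)-\lambda_\varphi(w)\ge A_B(w)-\tfrac14w(\Gamma),$$
with equality for $\varphi_0$ and the Gauss point. This computes $A_f$.

A closed point of degree $r$ on $F$ has $A=1$ and $S_F=1/r$. So the special valuations come exactly from rational sections.

The smooth surface $f^{-1}C$ has $\kappa=(\Gamma\cdot L^{n-1})$ singular fibers, each consisting of two $(-1)$-curves. On this surface, $4(P_R\cdot\Sigma)=4\Sigma^2+P_R^2+\kappa$. For $R\gg0$ and $0\le x\le2$, the Zariski decomposition gives
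$$\operatorname{vol}(P_R-x\Sigma)=(P_R-x\Sigma)^2+\kappa\max(x-1,0)^2 .$$
The integral over $[0,2]$ is $P_R^2-\frac23(2\Sigma^2+\kappa)$. Since $\deg\Lambda_R=P_R^2/(4(L^n))$, the formula for $W$ follows. Theorem 5.1 now gives the criterion in Theorem C.

Finally, let $f$ be a standard conic bundle over $\mathbb P^2$ with $\deg\Gamma\ge4$, and let $L=\mathcal O(1)$. The relative Picard number is one. A rational section would therefore have degree $1/2$ on a line in a singular fiber, so there is none.

The curve $\Gamma$ is nodal, so $w(\Gamma)\le A_B(w)$. Since $\mathbb P^2$ is K-semistable, $\int A_B\,d\nu\ge3\|\nu\|_L$. Therefore
$$\int A_f\,d\nu+\nabla_{K_f}\|\nu\|_L\ge\Big(\frac94-3+\frac{\deg\Gamma}4\Big)\|\nu\|_L\ge\frac14\|\nu\|_L ,$$
and Corollary B applies. ∎
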